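\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\bP{{\mathbb P}}
\newcommand\oZ{{\overline{\mathbb Z}}}
\newcommand\wS{{\widetilde S}}
\newcommand\cA{{\mathcal A}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cV{{\mathcal V}}
\newcommand\cX{{\mathcal X}}
\newcommand\cY{{\mathcal Y}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\End}{End}
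\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Andr\'e--Oort for the non-abelian Hodge locus]{An Andr\'e--Oort theorem for the non-abelian Hodge locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study integral variations of Hodge structure of a fixed complex rank on the fibers of a smooth projective family, with no bound on the coefficient field. For anisotropic monodromy, and for arbitrary monodromy over a projective base, we prove (1) that they have bounded height up to the monodromy of the family, and (2) that if a Zariski dense set of fibers carry one with infinite monodromy, then a non-unitary variation persists on every fiber. In particular, for $n<2\sqrt{g+1}$, a single proper algebraic subvariety of $\cM_g$ contains every curve carrying an anisotropic local system of geometric origin of rank $n$ with infinite monodromy.
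\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cY\to S$ be a smooth projective morphism with connected fibers over a connected quasi-projective complex variety, and let $\Pi$ be the fundamental group of a fiber. Deligne \cite{Del} showed that a single fiber carries finitely many polarized $\Z$-variations of Hodge structure ($\Z$-PVHS) of given rank, counted as local systems. Engel and Tayou \cite{ET} extended this to all fibers at once when the monodromy is $\Q$-anisotropic, and showed that the corresponding non-abelian Hodge locus is algebraic.

These theorems fix the rank over $\Z$. But local systems of geometric origin come with coefficient fields. A curve in a quaternionic Shimura variety carries a local system of rank three whatever the totally real field is, while the rank over $\Z$ grows with that field. So for a fixed complex rank there are infinitely many non-abelian Hodge loci to consider, and we ask:
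\begin{enumerate}
\item[(Q1)] Is there a form of Deligne's theorem which is uniform both in the fiber and in the coefficient field?
\item[(Q2)] When can the union of all these loci be Zariski dense in $S$?
\end{enumerate}

\begin{definition}
A {\it $\oZ$-PVHS} of rank $n$ on $Y_s$ is a representation $\rho\colon\pi_1(Y_s)\to\GL_n(\oZ)$ all of whose Galois conjugates underlie polarized complex variations of Hodge structure ($\C$-PVHS). It is {\it anisotropic} if every element of its image is semisimple.

A complex representation of $\pi_1(Y_s)$ {\it persists along $S$} if, after transport along any path in $S$, it underlies a $\C$-PVHS on the fiber at the end of the path.
\end{definition}

Complex direct factors of a $\Z$-PVHS, and in particular local systems of geometric origin, are $\oZ$-PVHS's. They are anisotropic if the $\Z$-PVHS has $\Q$-anisotropic monodromy in the sense of \cite{ET}, or if one of their conjugates is unitary. Unitary representations always persist. We count conjugates as points of the character variety.

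\begin{theorem}\label{main}
Fix $n\geq1$ and $\epsilon>0$.
\begin{enumerate}
\item Up to the action of $\pi_1(S)$, the anisotropic $\oZ$-PVHS's of rank $n$ on the fibers of $\cY\to S$ form a set of bounded height in the character variety of $\Pi$.
\item There is a partition of $S$ into finitely many smooth, connected, locally closed subvarieties $S_i$ with the following property. If $s\in S_i$ and $\rho$ is an anisotropic $\oZ$-PVHS of rank $n$ on $Y_s$, then the proportion of conjugates of $\rho$ which fail to persist along $S_i$ is less than $\epsilon$.
\end{enumerate}
If $S$ is projective, both statements hold without the word ``anisotropic''.
\end{theorem}

If the trace field has degree at most $1/\epsilon$, then all conjugates persist in (2), and (1) leaves finitely many characters by Northcott's theorem. This is the situation of \cite{ET}. The point of Theorem \ref{main} is that one finite partition serves for all number fields. It leads to our answer to Q2.

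\begin{theorem}\label{AO}
Let $S$ be smooth, and suppose that no non-unitary representation of rank $n$ persists along $S$. Let $\cL\subset S$ be the set of $s$ for which $Y_s$ carries a $\oZ$-PVHS of rank $n$ with infinite monodromy, and let $\cL_a\subset\cL$ be the set where it can be chosen anisotropic. Then:
\begin{enumerate}
\item $\cL_a$ is not Zariski dense in $S$;
\item $\cL$ lies in a nowhere dense closed analytic subset of $S$. In particular, $\cL$ is not Zariski dense if $S$ is projective.
\end{enumerate}
\end{theorem}

This has the shape of the Andr\'e--Oort conjecture. In any family, each component of the Zariski closure of $\cL_a$ is special, in the sense that a non-unitary variation persists along its smooth locus. For the universal curve we can bound the dimension of such subvarieties.

\begin{corollary}\label{curves}
Let $g,n\geq2$. The curves of genus $g$ which carry an anisotropic $\oZ$-PVHS of rank $n$ with infinite monodromy lie in an algebraic subvariety of $\cM_g$ of dimension at most
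$$2g-4+\lfloor n^2/4\rfloor .$$
This subvariety is proper when $n<2\sqrt{g+1}$. In that range, the curves carrying any $\oZ$-PVHS of rank $n$ with infinite monodromy lie in a nowhere dense closed analytic subset.
\end{corollary}

For instance, outside one proper subvariety of $\cM_g$, a curve has no non-constant map to any compact quaternionic Shimura variety of neat level, over any totally real field. The coefficient of $g$ is optimal, since the double covers of a fixed arithmetic curve of genus two form a family of dimension $2g-6$.

\subsection{The non-abelian Hodge locus}
Simpson \cite[\S12]{Sim97} introduced the locus of flat bundles underlying a $\Z$-PVHS, proved it analytic, and conjectured it to be algebraic, by analogy with the theorem of Cattani--Deligne--Kaplan \cite{CDK}. The anisotropic case is the main result of \cite{ET}. Hu and Zuo \cite{HZ} study algebraicity for real local systems of rank two. Baldi and Lam \cite{BL} show that finiteness fails without integrality.

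In this analogy, bounding the rank over $\Z$ plays the role of bounding the norm of a Hodge class. Once the norm is unbounded, Zariski density of the classical Hodge locus is a question of Zilber--Pink type. Baldi, Klingler and Ullmo \cite{BKU} settle it in level at least three for components of positive period dimension, while isolated points remain open in general. Theorem \ref{AO} makes no distinction between isolated points and other components.

The closest earlier results with unbounded coefficients concern curves. Landesman and Litt \cite[Thm.~1.2.5]{LL} prove that an analytically very general curve of genus $g$, possibly punctured, has no $\oZ$-PVHS of rank $n<2\sqrt{g+1}$ with infinite monodromy. Their exceptional set is locally a countable union of analytic subsets. Applying \cite{ET} to each rank over $\Z$ makes its anisotropic part a countable union of algebraic subvarieties. For closed curves, Corollary \ref{curves} replaces this countable union by one subvariety. Lam \cite{Lam} proved finiteness for rank two local systems of geometric origin on curves of genus two and on four-punctured spheres, using the geometry of Shimura varieties in characteristic $p$.

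We do not know whether $\epsilon$ can be removed from Theorem \ref{main}. We also do not prove the algebraic statements for non-anisotropic monodromy over a non-compact base, and we do not treat open fibers. Anisotropy is used only through Lemma \ref{collar}(3).

\subsection{Strategy of the proof}
There are infinitely many representations to control, so we cannot treat them one at a time. We study their Galois orbits as probability measures on the character variety.

\subsubsection{Bounded height}
We reduce to families of curves. As in \cite{ET}, the issue is how far the Hodge metric travels across a long collar, and we use subharmonicity to bound it. With unbounded coefficients, the monodromy of the collar need not have finite order, and the distance need not be bounded. We bound it by the logarithm of the inverse gap between eigenvalues. This quantity is controlled on average over the conjugates, by Bilu's theorem and the product formula. The same pair of tools appears in Breuillard's proof of the height gap theorem \cite{Bre}, a result we also use.

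\subsubsection{Algebraicity}
The characters of $\C$-PVHS's lie in a totally real subspace. We show that they form a definable family as the curve degenerates. Let $Z$ be a subvariety of the character variety, of dimension $m$. An auxiliary polynomial, in the tradition of Fekete \cite{Fek} and Chinburg \cite{Chi}, shows that a generic integral point of $Z$ of bounded height has few conjugates in any definable set of real dimension less than $m$. So most conjugates of a generic $\oZ$-PVHS in $Z$ lie in an open subset of the real locus of $Z$ consisting of variations. By o-minimality, such open subsets cut out only finitely many loci in the base. We conclude with the definable Chow theorem, as in \cite{BKT}.

\subsection{Organization of the paper}
Section 2 fixes notation and describes the charts in which we work. The height bounds are proved in \S3, definability in \S4, and the Diophantine statements in \S5. We deduce the main results in \S6.

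\section{Variations of Hodge structure}

Until \S6.2, the base $S$ is smooth and connected, of dimension $N$. The rank $n$ is fixed.

\subsection{Standard facts}
A $\C$-PVHS is a local system $V$ with a flat Hermitian form $Q$ and a Griffiths transverse holomorphic filtration $F^\bullet$ of $V\otimes\cO$, such that $(-1)^pQ$ is positive definite on $F^p\cap(F^{p+1})^\perp$. These definite forms make up the Hodge metric. We write $(E,\theta)$ for the Higgs bundle $\bigoplus F^p/F^{p+1}$. A variation with a gap in its Hodge numbers splits, so we can always take $0\leq p<n$. We use the following facts.
\begin{enumerate}
\item[(H1)] On a projective manifold, $V$ is semisimple and its direct factors underlie $\C$-PVHS's \cite[\S1]{Del}. On a projective curve, $(E,\theta)$ is polystable of degree zero, and it is stable if $V$ is irreducible \cite{Sim92}.
\item[(H2)] On a hyperbolic Riemann surface, $\theta$ is bounded in terms of $n$ with respect to the hyperbolic metric \cite[\S10]{Gri}. Hence so are the curvature of $E$ and the differential of $\log\|v\|$, for any nonzero flat section $v$. The function $\log\|v\|$ is subharmonic, being a convex function of a harmonic metric.
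\item[(H3)] If a map $X\to Y$ of projective manifolds is surjective on fundamental groups, a local system on $Y$ underlies a $\C$-PVHS if and only if its pullback does \cite[Cor.~4.3]{Sim92}.
\end{enumerate}

\subsection{Characters}
Let $M$ be the variety of characters of semisimple representations $\Pi\to\GL_n(\C)$. Choose a finite symmetric generating set $\cG\ni1$ of $\Pi$ whose traces give a closed embedding $M\subset\C^{\cG}$. This embedding is defined over $\Q$. The {\it size} of the character $y$ of a semisimple representation $\rho$ is
$$\nu(y):=\inf\,\max_{\gamma\in\cG}\,\log\|\rho(\gamma)\|\geq0,$$
the infimum being over Hermitian norms on $\C^n$. It vanishes if $\rho$ is unitary. The coordinates of $y$ are at most $ne^{\nu(y)}$ in absolute value, and the eigenvalues of a word of length $l$ satisfy $|\log|\lambda||\leq l\,\nu(y)$.

Call $x\in M$ {\it integral} if it comes from a semisimple representation into $\GL_n(\oZ)$. Then let $\mu_x$ be the uniform probability measure on its Galois orbit, and put
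$$\hgt(x):=\int\nu\,d\mu_x .$$
The Weil height of $x$ is at most $\log n+\hgt(x)$.

Over the universal cover $\wS$, the fundamental groups of the fibers are identified with $\Pi$ up to conjugacy. Define
$$\cV:=\{(s,y)\in\wS\times M\mid y\text{ underlies a $\C$-PVHS on }Y_s\},$$
with slices $\cV_s\subset M$ and $\NL(y)\subset\wS$. Thus $y$ persists if and only if $\NL(y)=\wS$. The group $\Gamma=\pi_1(S)$ acts on $\wS\times M$ preserving $\cV$. It acts on $M$ through automorphisms of $\Pi$, so each element of $\Gamma$ changes $\nu$ by at most a bounded factor.

\subsection{Charts}
Put $r=e^{-4\pi}$. Consider a polydisk $\Delta$ with coordinates $w_1,\dots,w_N$, such that $\Delta^\circ=\{w_1\cdots w_a\neq0\}$ is identified with an open subset of $S$, for some $a\geq0$. Let $\cX\to\Delta$ be a family of stable curves of genus at least two, smooth over $\Delta^\circ$. Suppose that over $\Delta^\circ$ it maps to $\cY$, surjectively on the fundamental groups of the fibers.

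After shrinking $\Delta$, the nodes $e$ of the central fiber have disjoint neighborhoods
$$N_e=\{uu'=t_e(w),\ |u|,|u'|<1\},\qquad |t_e|\leq r^3,$$
where $t_e$ is a unit times a monomial in $w_1,\dots,w_a$. The complement of the sets $\{|u|,|u'|\leq r\}$ is a smooth, topologically trivial family. We call its components $U_j$ the {\it thick pieces}.

\begin{definition}
A {\it chart} is a product $\Omega\Subset\Delta$ of open sectors of angle less than $2\pi$ in $w_1,\dots,w_a$ and of disks in the other coordinates, together with a lift to $\wS$. It is {\it interior} if $a=0$. An integral character is {\it admissible} for $\Omega$ if it is anisotropic or if $\Omega$ is interior.
\end{definition}

On a chart we write $t_e=e^{2\pi i\tau_e}$, where $\re\tau_e$ is bounded and $L_e:=\im\tau_e\geq6$. The annulus $N_e\cap X_s$ is covered by the strip $0<\im\zeta<L_e$, with $u=e^{2\pi i\zeta}$, $u'=e^{2\pi i\zeta'}$ and $\zeta'=\tau_e-\zeta$. By (H3), the set $\cV_s$ can be computed on the curve $X_s$. From now on, $C$ denotes a constant which depends only on $n$, $\cG$ and the chart, and may change from line to line.

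\begin{lemma}\label{charts}
Every point of $\wS$ lies in an interior chart. After replacing $S$ by a finite \'etale cover of a dense Zariski open subset, $S$ is covered by the images of finitely many charts, whose coordinates are local coordinates on a smooth projective compactification.
\end{lemma}

\begin{proof}
Multiplying $\cY$ by $\bP^2$ if necessary, the theorems of Bertini and Lefschetz provide a smooth family of curves as above, Zariski locally on $S$. This gives the first statement. After a generically finite base change, the family extends to a stable family over a smooth projective compactification with normal crossings boundary \cite[2.24]{dJ}. The second statement follows by compactness.
\end{proof}

The next lemma is Simpson's argument from \cite[\S12]{Sim97}, which does not need integrality.

\begin{lemma}\label{analytic}
For each $y\in M$, the set $\NL(y)$ is a closed analytic subset of $\wS$. If $y$ is irreducible and persists, then its Hodge filtration on $X_s$ can be chosen holomorphically in $s$ on some open subset of any given interior chart.
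\end{lemma}

\begin{proof}
By (H1) we may assume that $y$ comes from an irreducible representation $\rho$. We work over an interior chart $\Omega$. If $\NL(y)\neq\emptyset$, then $\rho$ preserves a nondegenerate Hermitian form $Q$, unique up to a real scalar. In the relative Douady space of sections of the flag bundles of $\rho$, transversality is a closed analytic condition and being polarized by $\pm Q$ is an open one. We obtain an analytic space $\cH\to\Omega$ with image $\NL(y)\cap\Omega$.

This map is proper. Indeed, take points of $\cH$ over a convergent sequence in $\Omega$. By (H2), each $\rho(\gamma)$ has bounded norm for the Hodge metrics at a base point. Since $\rho(\Pi)$ spans the matrix algebra, these metrics are bounded up to scalars. Their determinant is $|\det Q|$, so they stay in a compact set. By (H2) again, the period maps are locally uniformly confined to compact subsets of the period domain, and Montel's theorem gives a convergent subsequence. Remmert's theorem now shows that the image is analytic. If the map is surjective, it is submersive at some smooth point and has a local section.
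\end{proof}

In particular, persistence can be tested on any nonempty open subset of $\wS$. So it is unaffected by the base change in Lemma \ref{charts}.

\section{Boundedness of heights}

Consider a $\C$-PVHS of rank $n$ on the annulus covered by the strip $0<\im\zeta<L$, with $L\geq6$. Sections are $\C^n$-valued functions satisfying $f(\zeta+1)=Tf(\zeta)$, where $T$ is the monodromy. The Hodge metric is a family of norms on $\C^n$ with $\|Tv\|_{\zeta+1}=\|v\|_\zeta$. Let $\delta$ be the minimum of $1$ and the distances between distinct eigenvalues of $T$. Put
$$d:=\sup_{v\neq0}\big|\log\|v\|_{i}-\log\|v\|_{i(L-1)}\big|.$$

\begin{lemma}\label{collar}
With constants depending only on $n$:
\begin{enumerate}
\item $\|T^{\pm1}\|_\zeta\leq C$ for $1\leq\im\zeta\leq L-1$, and the eigenvalues of $T$ satisfy $|\log|\lambda||\leq C/L$;
\item $d\leq C\log L$;
\item if $T$ is semisimple, then $d\leq C+C\log(1/\delta)$.
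\end{enumerate}
\end{lemma}

\begin{proof}
By (H2) on the strip, we have
\begin{equation}\label{lip}
\big|\nabla\log\|v\|_\zeta\big|\leq\frac{C}{\min(\im\zeta,\,L-\im\zeta)}.
\end{equation}
Integrating horizontally gives (1), the bound on eigenvalues coming from the line $\im\zeta=L/2$. Integrating vertically gives (2).

For (3), let $v$ be an eigenvector with eigenvalue $\lambda$. The function $\log\|v\|_\zeta+(\re\zeta)\log|\lambda|$ is periodic and subharmonic. Hence its mean $\varphi(b)$ over the circle $\im\zeta=b$ is convex in $b$. By \eqref{lip}, we have $|\varphi'(L/2)|\leq C/L$, and so $\varphi(L/2)\leq\varphi(b)+C$ for all $b$. Also $|\varphi(b)-\log\|v\|_{ib}|\leq C$ for $1\leq b\leq L-1$. For these $b$ we get
$$\|v\|_{iL/2}\leq C\|v\|_{ib}.$$

The projector onto the $\lambda$-eigenspace is $\prod_{\lambda'\neq\lambda}(T-\lambda')/(\lambda-\lambda')$. By (1), its norm at $ib$ is at most $C\delta^{1-n}$. Decomposing an arbitrary vector $v$ into eigenvectors gives
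$$\|v\|_{iL/2}\leq C\delta^{1-n}\|v\|_{ib}.$$
The same inequality for the dual variation says that $\|v\|_{ib}\leq C\delta^{1-n}\|v\|_{iL/2}$. Now take $b=1$ and $b=L-1$.
\end{proof}

Write $\avg$ for the average over the complex embeddings $\sigma$ of a sufficiently large number field. The Weil height of an algebraic unit is $h(\alpha)=\avg\log^+|\alpha^\sigma|$. For $\alpha\neq1$ and $0<\varrho<1$, put
$$m_\varrho(\alpha):=\avg\log^+\frac{\varrho}{|1-\alpha^\sigma|}.$$

\begin{lemma}\label{tail}
For every $\eta>0$ there are $\varrho,h_0>0$ such that $m_\varrho(\alpha)\leq\eta$ for every algebraic unit $\alpha\neq1$ with $h(\alpha)\leq h_0$.
\end{lemma}

\begin{proof}
Otherwise there are units $\alpha_k\neq1$ and numbers $\varrho_k\to0$ with $h(\alpha_k)\to0$ and $m_{\varrho_k}(\alpha_k)>\eta$. No value can occur infinitely often among the $\alpha_k$. So by Bilu's theorem \cite{Bil}, their Galois orbits equidistribute to the Haar measure on the unit circle.

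Fix $\varrho$ and let $f_\varrho(z)=\log\max(|1-z|,\varrho)$. As $1-\alpha_k$ is a nonzero algebraic integer, $\avg\log|1-\alpha_k^\sigma|\geq0$. Hence, for large $k$,
$$\eta<m_\varrho(\alpha_k)\leq\avg f_\varrho(\alpha_k^\sigma).$$
The function $f_\varrho(z)-\log^+|z|$ is bounded and continuous, so the right side tends to the mean of $f_\varrho$ on the unit circle. As $\varrho\to0$, this mean tends to the mean of $\log|1-z|$, which is zero. This is a contradiction.
\end{proof}

We will need to allow a few conjugates which are not variations.

\begin{definition}
The {\it defect} of an integral character $x$ at $s\in\wS$ is
$$\df(s,x):=\int_{M\setminus\cV_s}(1+\nu)\,d\mu_x .$$
It vanishes exactly when $x$ is a $\oZ$-PVHS on $Y_s$.
\end{definition}

\begin{proposition}\label{tight}
Let $\Omega$ be a chart and $\eta>0$. There are $\kappa,B>0$ such that, for all $s\in\Omega$ and all admissible $x$ with $\df(s,x)\leq\kappa$,
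$$\int\max(\nu-B,0)\,d\mu_x\leq\eta .$$
In particular, $\hgt(x)\leq B+\eta$, and $\int_A\nu\,d\mu_x\leq B\mu_x(A)+\eta$ for every $A\subset M$.
\end{proposition}

\begin{proof}
Lift the elements of $\cG$ to loops on $X_s$. Over $\Omega$, each is a fixed concatenation of paths in the thick pieces and of segments from $\zeta=i$ to $\zeta=\tau_e-i$. The thick paths have bounded hyperbolic length, since they are covered by a fixed finite set of coordinate disks of the family. If $\Omega$ is interior, then (H2) bounds $\nu$ on $\cV_s$, and we can take $\kappa=\eta$.

Otherwise $x$ is anisotropic. Let $\gamma_e\in\Pi$ be the image of the core of the annulus at $e$, and let $\delta_e(y)$ be its eigenvalue gap for $y$. As $\re\tau_e$ is bounded, Lemma \ref{collar} and \eqref{lip} give, for each conjugate $y\in\cV_s$ of $x$,
\begin{equation}\label{size}
\nu(y)\leq C+C\sum_e\min\big(\log L_e,\ \log(1/\delta_e(y))\big).
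\end{equation}

Let $R_e$ be the set of ratios of distinct eigenvalues of $\gamma_e$ for $x$. It consists of at most $n^2$ units different from $1$. For $\alpha\in R_e$, we have $|\log|\alpha^\sigma||\leq C/L_e$ if $x^\sigma\in\cV_s$, and $|\log|\alpha^\sigma||\leq C\nu(x^\sigma)$ in any case. Therefore
$$h(\alpha)\leq C/L_e+C\kappa .$$
Take $\varrho,h_0$ from Lemma \ref{tail} for a tolerance $\eta'$. Choose $L_0$ and $\kappa\leq\eta/2$ so that $h(\alpha)\leq h_0$ whenever $L_e\geq L_0$.

If $x^\sigma\in\cV_s$, the eigenvalues of $\gamma_e$ are bounded away from zero, so
$$\log(1/\delta_e(x^\sigma))\leq C+\log(1/\varrho)+\sum_{\alpha\in R_e}\log^+\frac{\varrho}{|1-\alpha^\sigma|}.$$
In \eqref{size}, use this bound when $L_e\geq L_0$, and the bound $\log L_0$ otherwise. With $B=C(1+\log L_0+\log(1/\varrho))$, the conjugates in $\cV_s$ contribute at most $C\eta'$ to the integral. The others contribute at most $\kappa$. It suffices to take $C\eta'\leq\eta/2$.
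\end{proof}

We next recall a form of Breuillard's height gap theorem.

\begin{theorem}[{\cite[Cor.~1.7]{Bre}}]\label{breuillard}
There are $l\geq1$ and $c>0$, depending only on $n$, with the following property. If a finite subset of $\GL_n(\overline\Q)$ contains $1$ and generates a group which is not virtually solvable, then some product of $l$ of its elements has an eigenvalue of Weil height greater than $c$.
\end{theorem}

\begin{proposition}\label{gap}
For each chart $\Omega$ there is $\epsilon_0>0$ with the following property. If $s\in\Omega$ and $x$ is an admissible $\oZ$-PVHS on $Y_s$ with infinite monodromy, then the proportion of non-unitary conjugates of $x$ is at least $\epsilon_0$.
\end{proposition}

\begin{proof}
The monodromy is not virtually solvable. Otherwise, being semisimple, the local system would split into rank one factors on a finite cover. All conjugates of these factors are unitary by (H1), so they have finite order by Kronecker's theorem.

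Theorem \ref{breuillard} therefore gives $\hgt(x)\geq c/l$. Let $A$ be the set of non-unitary characters, outside which $\nu$ vanishes. Proposition \ref{tight} with $\eta=c/2l$ gives $c/l\leq B\mu_x(A)+c/2l$.
\end{proof}

\section{Definability of the locus of complex variations}

The word {\it definable} refers to the o-minimal structure $\R_{\rm an,exp}$ \cite{DM}. A chart is a definable subset of $\C^N$, and the functions $\tau_e$ are definable on it. No arithmetic hypothesis is needed in this section.

\begin{proposition}\label{definable}
For every chart $\Omega$, the set $\cV\cap(\Omega\times M)$ is definable.
\end{proposition}

\begin{proof}
We embed the flat bundles into vector bundles which belong to a compact analytic family, and then describe Hodge filtrations by sections of these bundles.

\medskip\noindent{\it Step 1: Gluing data.}
Fix a base point in each thick piece, and paths from it to the points $\zeta=i$ or $\zeta'=i$ of the adjacent annuli. A local system $V$ on $X_s$, framed at the base points, is given by representations $\rho_j$ of the groups $\pi_1(U_j)$ and by matrices $g_e$ of parallel transport across the annuli. Its character is a regular function of these data.

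On an annulus, dropping the index $e$, a section has flat coordinates $f(\zeta)$ from one end and $f'(\zeta')=gf(\zeta)$ from the other. The monodromies $T$ and $T'=gT^{-1}g^{-1}$ at the two ends are fixed words in the $\rho_j$. Choose $A$ with $e^{2\pi iA}=T$, and put $A'=-gAg^{-1}$. The functions $\phi=e^{-2\pi i\zeta A}f$ and $\phi'=e^{-2\pi i\zeta'A'}f'$ are single-valued, and
$$\phi'=\Theta\phi,\qquad\text{where }\ \Theta:=g\,e^{2\pi i\tau A}.$$

Suppose that $V$ is a $\C$-PVHS, and take frames which are orthonormal for the Hodge metric. By (H2), the $\rho_j$ lie in a fixed compact set. By Lemma \ref{collar}, $\|g^{\pm1}\|\leq L^C$. Define $A$ by a branch of the logarithm whose cut is at angular distance at least $\pi/n$ from the eigenvalues of $T$. Cauchy's formula, applied to $T$ and to $T'^{-1}$, bounds both $A$ and $A'$. With Lemma \ref{collar}(1), we obtain
\begin{equation}\label{bounds}
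\|g^{\pm1}\|\leq L^C,\qquad\|A\|,\|A'\|\leq C,\qquad|\im\alpha|\leq C/L
\end{equation}
for all eigenvalues $\alpha$ of $A$.

From now on we consider all data satisfying these bounds, whether or not they come from a variation. They form a definable set. The matrix $e^{2\pi i\zeta A}$ is a definable function of the data and of $\zeta$, for $\re\zeta$ bounded and $0\leq\im\zeta\leq L$. Indeed, the Jordan decomposition is semialgebraic, and the argument $2\pi\re(\zeta\alpha)$ of $e^{2\pi i\zeta\alpha}$ is bounded by \eqref{bounds}. In particular, $\Theta$ is definable.

\medskip\noindent{\it Step 2: A compact family of bundles.}
By \eqref{bounds}, we have $\|\Theta^{\pm1}\|\leq|t|^{-k_0}$ for a fixed integer $k_0$. Put $k=3k_0+1$, and
$$P=t^k\Theta,\qquad P'=t^k\Theta^{-1},\qquad\Phi=u^kI+u'^k\Theta .$$
Since $|t|\leq r^3$, we have $\|P\|,\|P'\|\leq r^{2k+1}$. On the annulus,
\begin{equation}\label{glue}
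\Phi\phi=(u^kI+u^{-k}P)\,\phi=(u'^kI+u'^{-k}P')\,\phi'.
\end{equation}

Let $\cP$ be the reduced analytic space of tuples $p=(\rho_j,A_e,A'_e,P_e,P'_e)$ subject only to the conditions
$$e^{2\pi iA_e}=T_e,\qquad e^{2\pi iA'_e}=T'_e,\qquad\|P_e\|,\|P'_e\|<r^{2k}.$$
For such a tuple, $u^kI+u^{-k}P$ is invertible on the ring $r<|u|<1$, and likewise at the other end. Define a holomorphic vector bundle $\cE$ on $\cX\times\cP$ as follows. On $U_j$ it is the flat bundle of $\rho_j$, and on $N_e$ it is trivial. On the two rings, the transition maps are
$$(u^kI+u^{-k}P)\,e^{-2\pi i\zeta A}\qquad\text{and}\qquad(u'^kI+u'^{-k}P')\,e^{-2\pi i\zeta'A'}.$$

The data of Step 1 determine a point $p$ in a fixed compact subset $K\subset\cP$. By \eqref{glue}, there is a holomorphic map $V\otimes\cO\to\cE_{s,p}$ which is the identity on the thick pieces and is given by $\Phi$ on the annuli. It is an isomorphism outside a finite set.

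\medskip\noindent{\it Step 3: Sections.}
Let $\omega$ be the relative dualizing sheaf of $\cX$, which is relatively ample. For all large $\ell$, the bundle $\cE\otimes\omega^\ell$ has no $H^1$ on the fibers over the compact set $\overline\Omega\times K$. Near this set its direct image is locally free and commutes with base change \cite[Ch.~III--IV]{BS}. Choose finitely many local frames of the direct image, and finitely many relatively compact coordinate patches on $\cX$ which trivialize the bundles. The sections in these frames are then given by restricted analytic functions. Thus all the sections of all the bundles $\cE_{s,p}\otimes\omega^\ell$ form a definable family.

View these as meromorphic sections of $V\otimes\omega^\ell$. Their flat coordinates are also definable. On the patches of the thick pieces this is clear. On the part $0\leq\re\zeta\leq1$ of a strip, the flat coordinates are obtained by applying the definable matrix $e^{2\pi i\zeta A}\Phi^{-1}$.

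\medskip\noindent{\it Step 4: Hodge filtrations.}
Any $n$ generically independent sections of $\cE_{s,p}\otimes\omega^\ell$, together with a list of ranks, define a filtration of $V\otimes\cO$ by subbundles. At the finitely many points where the sections degenerate, the flag is the limit of the nearby flags. So the flag is a definable function of the point and of all the parameters. Griffiths transversality, and the existence of a flat Hermitian form polarizing the flag at every point, are first-order conditions.

If $\ell$ is large enough, every Hodge filtration arises in this way. Indeed, by (H2) and Gauss--Bonnet, all quotient bundles of $F^q/F^{q+1}$ have degree at least $-C$. The same then holds for $F^q$. So $F^q\otimes\omega^\ell$ is globally generated for $\ell$ beyond a uniform bound, and its sections are sections of $\cE_{s,p}\otimes\omega^\ell$.

Hence the pairs consisting of $s\in\Omega$ and the character of a $\C$-PVHS on $X_s$ form the image of a definable set under a definable map. By (H3), $\cV\cap(\Omega\times M)$ is the preimage of this set under the algebraic map which pulls back characters to $X_s$.
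\end{proof}

\section{Galois orbits in definable sets}

Besides the basic theory in \cite{vdD}, we use two facts. A definable set is a finite union of real analytic submanifolds \cite{DM}. A Hausdorff limit of members of a bounded definable family of compact sets is definable, and its dimension is at most the largest dimension of a member \cite{vdD2,LS}.

In the next two lemmas, $Z\subset M$ is a closed subvariety of dimension $m\geq1$, defined and irreducible over $\Q$. A sequence in $Z$ is {\it generic} if each proper closed $\Q$-subvariety contains only finitely many of its terms.

\begin{lemma}\label{null}
Let $x_k\in Z$ be a generic sequence of integral characters of bounded height, and suppose that $\mu_{x_k}$ converges weakly to $\mu$. Then $\mu(A)=0$ for every definable set $A\subset\C^\cG$ of real dimension less than $m$.
\end{lemma}

\begin{proof}
Complexify local analytic parametrizations of $A$. This covers $A$ by countably many compact sets $K=\psi(\overline{\mathbb D}{}^{m-1})$, where $\mathbb D$ is the unit disk and $\psi$ is holomorphic near the closed polydisk of radius $e$. We show that $\mu(K)=0$.

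Fix $\kappa>0$ and let $d$ be large. There are at least $cd^m$ monomials of degree at most $d$ which are linearly independent on $Z$, for some $c>0$. Their combinations $P$ with integer coefficients in $[0,e^d]$ number at least $\exp(cd^{m+1})$. By Cauchy's inequalities, the Taylor coefficients of $P\circ\psi$ satisfy $|a_I|\leq e^{c'd-|I|}$, where $c'$ depends only on $\psi$.

The terms with $|I|>(c'+\kappa+1)d$ contribute $o(e^{-\kappa d})$ on the unit polydisk. There are $O(d^{m-1})$ other coefficients. To specify them all within $e^{-(\kappa+1)d}$ takes $\exp(O(d^m))$ boxes. So for large $d$, two of our polynomials fall in the same box. Their difference $P$ is nonzero on $Z$, has integer coefficients of size at most $e^d$, and satisfies $|P|<e^{-\kappa d}$ on $K$.

Let $U\supset K$ be the open set where this inequality holds, and let $H$ bound $\log n+\hgt(x_k)$. For large $k$, the number $P(x_k)$ is a nonzero algebraic integer. Hence
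$$0\leq\int\log|P|\,d\mu_{x_k}\leq-\kappa d\,\mu_{x_k}(U)+(2+H)d .$$
It follows that $\mu(K)\leq\mu(U)\leq(2+H)/\kappa$. Now let $\kappa\to\infty$.
\end{proof}

\begin{lemma}\label{uniform}
Let $(A_s)_{s\in\Omega}$ be a definable family of subsets of $\C^\cG$ of real dimension less than $m$, and let $H,\eta>0$. There is a proper closed $\Q$-subvariety $Z'\subset Z$ such that $\mu_x(A_s)<\eta$ for all $s\in\Omega$ and all integral $x\in Z\setminus Z'$ with $\hgt(x)\leq H$.
\end{lemma}

\begin{proof}
There are only countably many $\Q$-subvarieties. So if the lemma fails, there is a generic sequence $x_k$ of height at most $H$ with $\mu_{x_k}(A_{s_k})\geq\eta$ for some $s_k$. By the height bound, the measures $\mu_{x_k}$ are tight. In particular, there is a closed ball $O$ outside which each has mass at most $\eta/2$.

Pass to a subsequence along which $\mu_{x_k}\to\mu$ weakly and the closures of $A_{s_k}\cap O$ have a Hausdorff limit $A$. Each closed neighborhood of $A$ has $\mu$-mass at least $\eta/2$, so $\mu(A)\geq\eta/2$. But $A$ is definable of dimension less than $m$, which contradicts Lemma \ref{null}.
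\end{proof}

\begin{lemma}\label{chains}
A descending chain of definable closed analytic subsets of a chart $\Omega$ stabilizes. So does an ascending chain whose members belong to one definable family.
\end{lemma}

\begin{proof}
The regular locus of an analytic set is the locus where it is locally the graph of a complex differentiable map. This locus is definable, uniformly in families, and its connected components correspond to the irreducible components. So the number of irreducible components is finite, and bounded in a definable family. List the numbers of components of dimensions $N,\dots,0$. This list increases strictly in the lexicographic order under a proper inclusion, and both claims follow.
\end{proof}

The next proposition is the source of all our uniformity in the coefficient field.

\begin{proposition}\label{finite}
Let $\Omega$ be a chart and $H,\eta>0$. There is a finite collection $\cD$ of definable closed analytic subsets of $\Omega$ with the following property. For every $s\in\Omega$ and every integral $x$ with $\hgt(x)\leq H$, there is $D\in\cD$ containing $s$ such that
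$$\mu_x\big(\{y\in\cV_s\mid D\not\subset\NL(y)\}\big)<\eta .$$
\end{proposition}

\begin{proof}
We prove the statement for the points $x$ of a $\Q$-irreducible closed subvariety $Z\subset M$, by induction on $m=\dim Z$. All conjugates of such a point lie in $Z$.

A representation which preserves a nondegenerate Hermitian form satisfies $y(\gamma^{-1})=\overline{y(\gamma)}$. These equations, for $\gamma\in\cG$, define a real form of the vector space $\C^\cG$. Let $Z_\R$ be its intersection with $Z$. Then $Z\cap\cV_s\subset Z_\R$, and $Z_\R$ has real dimension at most $m$.

Let $W_s$ be the interior of $Z\cap\cV_s$ in $Z_\R$, and put $A_s=(Z\cap\cV_s)\setminus W_s$. By Proposition \ref{definable}, these are definable families. The set $A_s$ lies in the frontier of $Z_\R\setminus\cV_s$. So it has dimension less than $m$, and is empty if $m=0$. By Lemma \ref{uniform} and the induction hypothesis, it suffices to treat those $x$ for which $\mu_x(A_s)<\eta$ for all $s$.

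For $y\in Z_\R$, define
$$D(y):=\{s\in\Omega\mid y\in W_s\}\subset\NL(y).$$
We claim that these sets are closed analytic, and finite in number. For an open set $O\subset Z_\R$, let
$$D(O):=\Omega\cap\bigcap_{y'\in O}\NL(y'),$$
which is closed analytic by Lemma \ref{analytic}. Then $D(y)$ is the increasing union of the sets $D(O)$, as $O$ runs through smaller and smaller balls around $y$. By Lemma \ref{chains}, this union stabilizes. Hence $D(y)=D(O)$ for every small enough neighborhood $O$ of $y$.

We can take $O$ in a fixed countable basis of the topology, so there are only countably many distinct sets $D(y)$. On the other hand, $D(y)=D(y')$ is a definable equivalence relation. It has a definable set of representatives, and a countable definable set is finite. This proves the claim.

Let $\cD$ consist of $\Omega$ and all intersections of sets $D(y)$. Given $s$ and $x$, let $D$ be the intersection of the $D(y)$ over the conjugates $y\in W_s$ of $x$, or $D=\Omega$ if there are none. Then $s\in D$, and $D\subset\NL(y)$ for every conjugate $y$ in $\cV_s\setminus A_s$.
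\end{proof}

\section{Algebraicity and the Andr\'e--Oort property}

\subsection{The exceptional locus}
The sets given by Proposition \ref{finite} depend on $\eta$, and need not glue from one chart to another. We obtain a global set by letting the defect tend to zero.

\begin{theorem}\label{exceptional}
Fix $0<\epsilon\leq1$. Let $S(\epsilon)$ be the set of $s\in S$ for which $Y_s$ carries a $\oZ$-PVHS of rank $n$ such that a proportion at least $\epsilon$ of its conjugates fail to persist along $S$. Define $S_a(\epsilon)$ likewise, using anisotropic $\oZ$-PVHS's. Then $S(\epsilon)$ lies in a nowhere dense closed analytic subset of $S$, and $S_a(\epsilon)$ is not Zariski dense.
\end{theorem}

\begin{proof}
We prove the two statements together. For the first, we use interior charts, and let $\cA$ be the set of integral characters with a proportion at least $\epsilon$ of non-persistent conjugates. For the second, we make the base change of Lemma \ref{charts}, use all charts, and keep only the anisotropic characters in $\cA$. In both cases, $\cA$ is $\Gamma$-invariant and its elements are admissible. Define
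$$\Sigma(\eta):=\{s\in\wS\mid\df(s,x)\leq\eta\text{ for some }x\in\cA\},\qquad\Sigma:=\bigcap_{\eta>0}\Sigma(\eta).$$
The set $\Sigma$ contains the preimage of $S(\epsilon)$, respectively $S_a(\epsilon)$. It is $\Gamma$-invariant, because each element of $\Gamma$ changes the defect by at most a bounded factor.

Fix a chart $\Omega$. We claim that for each $0<\eta<\epsilon$, there are $0<\eta_1\leq\eta/4$ and a definable closed analytic subset $D_\eta\subsetneq\Omega$ with
\begin{equation}\label{sandwich}
\Sigma(\eta_1)\cap\Omega\ \subset\ D_\eta\ \subset\ \Sigma(\eta).
\end{equation}
Take $\kappa,B$ from Proposition \ref{tight} for the tolerance $\eta/4$, and put
$$\eta_1=\min(\kappa,\eta/4),\qquad\eta_2=\frac{\eta}{4(1+B)}.$$
Let $\cD$ be given by Proposition \ref{finite} for the height $B+\eta/4$ and the tolerance $\eta_2$.

Suppose that $s\in\Omega$ and $x\in\cA$ satisfy $\df(s,x)\leq\eta_1$. Then $\hgt(x)\leq B+\eta/4$. So there is $D\in\cD$ containing $s$ for which the set $A=\{y\in\cV_s\mid D\not\subset\NL(y)\}$ has $\mu_x(A)<\eta_2$. For every $s'\in D$ we have $\cV_s\setminus A\subset\cV_{s'}$, and hence
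$$\df(s',x)\leq\df(s,x)+\int_A(1+\nu)\,d\mu_x\leq\eta_1+(1+B)\eta_2+\eta/4\leq\eta .$$
Thus $D\subset\Sigma(\eta)$. Moreover $D\neq\Omega$. Otherwise all conjugates in $\cV_s\setminus A$ would persist, by Lemma \ref{analytic}, while the remaining ones have mass at most $\eta_1+\eta_2<\epsilon$. The union of the finitely many sets $D$ obtained in this way satisfies \eqref{sandwich}.

Apply the claim again with $\eta_1$ in place of $\eta$, and continue. We obtain a descending chain of definable closed analytic subsets of $\Omega$ whose intersection is $\Sigma\cap\Omega$. By Lemma \ref{chains}, the chain stabilizes. So $\Sigma\cap\Omega$ is a proper, definable, closed analytic subset of $\Omega$.

Being $\Gamma$-invariant, $\Sigma$ descends to a nowhere dense closed analytic subset of $S$. This proves the first statement. In the second case, finitely many charts cover $S$, so this subset is definable. A definable closed analytic subset of an algebraic variety is algebraic \cite{PS}, and the second statement follows.
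\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
By Noetherian induction, it suffices to find a smooth dense open subset of each irreducible closed subvariety of $S$ over which (1) holds, and which can serve as a stratum in (2). After resolving singularities, we may assume that this subvariety is $S$ itself and is smooth. We may also assume $\epsilon\leq1$.

In the anisotropic case, Lemma \ref{charts} reduces us to finitely many charts. Proposition \ref{tight}, with zero defect, bounds the height on each of them. For (2), we remove the Zariski closure of $S_a(\epsilon)$, which is a proper subset by Theorem \ref{exceptional}.

If $S$ is projective, then finitely many interior charts cover it, and all integral characters are admissible. So the same proof of (1) applies. The set $S(\epsilon)$ is not Zariski dense, by Theorem \ref{exceptional} and Chow's theorem, and this gives (2).
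\end{proof}

\begin{proof}[Proof of Theorem \ref{AO}]
By Lemma \ref{charts} and Proposition \ref{gap}, there are a dense Zariski open set $S^\circ\subset S$ and $0<\epsilon_0\leq1$ with the following property. On a fiber over $S^\circ$, any anisotropic $\oZ$-PVHS of rank $n$ with infinite monodromy has a proportion at least $\epsilon_0$ of non-unitary conjugates. By hypothesis, none of these persist. So $\cL_a\cap S^\circ\subset S_a(\epsilon_0)$, and Theorem \ref{exceptional} gives (1).

A $\oZ$-PVHS which is not anisotropic has no unitary conjugate. Hence $\cL\setminus\cL_a\subset S(1)$, and (2) follows from (1) and Theorem \ref{exceptional}.
\end{proof}

\subsection{The universal curve}
It remains to bound the dimension of a family of curves along which a variation persists. The argument is a quantitative version of the one in \cite{LL}, with the kernel of the Higgs field in place of the Harder--Narasimhan filtration.

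\begin{proposition}\label{dimension}
Let $\cX\to S$ be a smooth family of curves of genus $g\geq2$ over a smooth connected base, such that $S\to\cM_g$ is generically finite onto its image. If a non-unitary representation of rank $n$ persists along $S$, then $\dim S\leq2g-4+\lfloor n^2/4\rfloor$.
\end{proposition}

\begin{proof}
By (H1), we may assume that the representation is irreducible. By Lemma \ref{analytic}, there is a point $s$ near which the Hodge filtration varies holomorphically, and at which the Kodaira--Spencer map $T_sS\to H^1(X,T_X)$ is injective, where $X=X_s$. We have $\theta\neq0$, as the representation is not unitary.

Let $\mathfrak g^{-k}\subset\End E$ be the part which lowers the Hodge degree by $k$, and put
$$\cK:=\ker(\ad\theta\colon\mathfrak g^{-1}\to\mathfrak g^{-2}\otimes\omega_X).$$
Then $\theta$ gives an injection of sheaves $T_X\to\cK$. If the Hodge numbers are $h^p$, the rank of $\cK$ is at most $\sum h^ph^{p-1}\leq\lfloor n^2/4\rfloor$.

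We claim that $T_sS$ maps to zero in $H^1(X,\cK)$. Lift a tangent vector locally to holomorphic vector fields $\xi_i$ on the total space. The derivatives of the Hodge flag along the $\xi_i$ are local sections $b_i$ of $\End(V\otimes\cO_X)/F^0$, and $b_i-b_j=\theta(\xi_i-\xi_j)$. Let $k\geq1$ be minimal such that all $b_i$ lie in $F^{-k}$, and let $\bar b_i$ be their classes in $\mathfrak g^{-k}$.

In a holomorphic frame adapted to the flag, write the connection matrix as $a\,dz+b\,ds$, where $z$ is a fiber coordinate and $\xi_i=\partial_s$. Then $a$ lies in $F^{-1}$ for all nearby $s$, and flatness reads
$$\partial_zb-\partial_sa+[a,b]=0 .$$
Reducing modulo $F^{-k}$ along $X$ gives $[\theta,\bar b_i]=0$. If $k\geq2$, the $\bar b_i$ glue to a nonzero nilpotent endomorphism of the stable Higgs bundle $E$, which is impossible. So $k=1$, and the $\bar b_i$ are sections of $\cK$ with coboundary $\theta(\xi_i-\xi_j)$. This proves the claim. It follows that
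$$\dim S\leq h^0(\cK/T_X).$$

Let $\cQ\subset\cK/T_X$ be the subsheaf generated by global sections, and let $q<\operatorname{rk}\cK$ be its rank. There is an injection $\cO_X^q\to\cQ$ with torsion cokernel of length $\deg\cQ$. Therefore
$$h^0(\cK/T_X)=h^0(\cQ)\leq q+\deg\cQ .$$
The preimage $\cK'\subset\cK$ of $\cQ$ is a Higgs subsheaf of the polystable Higgs bundle $\End E$, so $\deg\cK'\leq0$. Suppose that equality holds. Then $\cK'$ is a direct summand, and there is a projection $\pi$ onto it which commutes with $\ad\theta$. The grading operator $G$ of $E$ satisfies $[\theta,G]=\theta$. Since $\theta$ takes values in $\cK'$, we get
$$\theta=\pi[\theta,G]=[\theta,\pi G]=0,$$
a contradiction. Thus $\deg\cQ=\deg\cK'+2g-2\leq2g-3$, and $\dim S\leq2g-4+\operatorname{rk}\cK$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
Take an irreducible component of the Zariski closure of the anisotropic locus in $\cM_g$. Choose a smooth connected variety $S$, dominant and generically finite over this component, which carries the corresponding family of curves. Then $\cL_a$ is Zariski dense in $S$. By Theorem \ref{AO}(1), a non-unitary representation of rank $n$ persists along $S$, and Proposition \ref{dimension} gives the bound.

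This bound is less than $3g-3$ exactly when $n<2\sqrt{g+1}$. In that case, Proposition \ref{dimension} shows that no non-unitary representation of rank $n$ persists along the moduli space of curves with level three structure. Apply Theorem \ref{AO}(2) to that space, and take the image under the finite map to $\cM_g$.
\end{proof}

\end{document}
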